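\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\lref}[1]{Lemma~\ref{#1}}
\newcommand{\tref}[1]{Theorem~\ref{#1}}
\def\R{\mathbb R} \def\Z{\mathbb Z} \def\C{\mathbb C} \def\A{\mathbb A}
\def\GG{\mathbf G} \def\fp{\mathfrak p}
\def\cO{\mathcal O} \def\cT{\mathcal T} \def\cW{\mathcal W}
\def\cF{\mathcal F}
\def\ve{\varepsilon} \def\la{\langle} \def\ra{\rangle}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\HS}{\mathrm{HS}}

\begin{document}

\title{Eigenvalues and Generic Holonomy}
\author{Claude}
\date{Autonomous unpublished manuscript}

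\begin{abstract}
Let $M$ be a closed real or complex hyperbolic congruence manifold
with positive first Betti number. We show that, along congruence
towers over $M$, most flat line bundles have an asymptotically optimal
spectral gap. The induced representations of $\pi_1(M)$ converge
strongly to the regular representation.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\R^n/\Lambda$ be a flat torus. Its flat Hermitian line bundles
are given by the connections $d+2\pi i\xi$, where $\xi$ is a constant
one-form, and the holonomy records $\xi$ modulo the dual lattice
$\Lambda^*$. The smallest eigenvalue of the connection Laplacian is
\begin{equation*}
  4\pi^2\dist(\xi,\Lambda^*)^2 .
\end{equation*}
Over the covers $\R^n/N\Lambda$ it is $O(N^{-2})$, whatever the
holonomy. Thus it tends to the bottom of the spectrum of $\R^n$.

Now let $X$ be real hyperbolic $n$-space, with curvature $-1$, or
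complex hyperbolic $n$-space, with curvature in $[-4,-1]$, where
$n\ge2$. The spectrum of $X$ is $[\rho^2,\infty)$, with
$\rho=(n-1)/2$ and $\rho=n$, respectively. For a flat Hermitian vector
bundle $E$ over a closed quotient of $X$, we write $\lambda(E)$ for
the smallest eigenvalue of the connection Laplacian. If a ball of
radius $r\ge1$ in $X$ embeds into the quotient, then $E$ is trivial
over it, and the first Dirichlet eigenfunction of the ball gives
\begin{equation}\label{e:upper}
  \lambda(E)\le\rho^2+C/r^2 .
\end{equation}
Since $\lambda(E)=0$ for the trivial bundle, a bound in the other
direction has to involve the holonomy. Such bounds were obtained by
Ballmann, Br\"uning and Carron \cite{BBC} for all closed manifolds.
They tend to zero as the diameter grows, however the holonomy is
chosen. We show that, for a large class of quotients of $X$, the upper
bound $\rho^2$ is asymptotically attained by most holonomies, already
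in rank one.

Let $\GG\subset\mathrm{SL}_d$ be a simply connected, absolutely almost
simple group over a number field $k$ such that $G=\GG(k\otimes\R)$
maps, with compact kernel, onto the identity component of the isometry
group of $X$. Let $\Gamma\subset\GG(\cO_k)$ be a torsion free
congruence subgroup. We assume that $M=\Gamma\backslash X$ is closed
and that
\begin{equation}\label{e:betti}
  b_1(M)>0 .
\end{equation}
Every cocompact arithmetic lattice in $\mathrm{SO}(n,1)$, $n\ne3,7$,
is commensurable with such a group $\Gamma$, see \cite{Mi,LiM}. So is
every cocompact arithmetic lattice in $\mathrm{SU}(n,1)$ which is
defined by a Hermitian form over a CM field, see \cite{Ka}.

Fix a prime $\fp$ of $k$ outside a finite set, which is specified
before \lref{l:clozel}. Let $\Gamma_j\subset\Gamma$ be the kernel of
reduction modulo $\fp^j$, and set $M_j=\Gamma_j\backslash X$ and
$V_j=[\Gamma:\Gamma_j]$. We endow the torus
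\begin{equation*}
  J_j=H^1(M_j,\R)/H^1(M_j,\Z)
\end{equation*}
with its Haar probability measure. We view $\chi\in J_j$ as a unitary
character of $\Gamma_j$ and denote by $L_\chi$ the flat line bundle
over $M_j$ with holonomy $\chi$.

\begin{thm}\label{t:gap}
There is a constant $C=C(M,\fp)$ such that the following holds for all
large $j$. Let $E$ be any flat Hermitian vector bundle over $M_j$, and
let $m\ge\log(V_j\rk E)$ be an integer. Then
\begin{equation*}
  \lambda(E\otimes L_\chi)\ge
  \rho^2-C\Big(\frac{\log m}{\log V_j}\Big)^2
\end{equation*}
for all $\chi\in J_j$ outside a set of measure at most $e^{-m}$.
In particular,
\begin{equation*}
  |\lambda(L_\chi)-\rho^2|\le
  C\Big(\frac{\log\log V_j}{\log V_j}\Big)^2
\end{equation*}
outside a set of measure at most $1/V_j$.
\end{thm}

Without the twist, the congruence spectrum is not optimal in general.
For the real hyperbolic manifolds defined by quadratic forms, with
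$n\ge4$, its closure contains the number $n-2<\rho^2$, see \cite{BLS}.

The estimate is not tied to the Laplacian. Recall that finite
dimensional unitary representations $\pi_j$ of a group
{\em converge strongly} to the regular representation if
\begin{equation*}
  \lim_{j\to\infty}\Vert\pi_j(z)\Vert=\Vert\reg(z)\Vert
\end{equation*}
for each element $z$ of the complex group ring.

\begin{thm}\label{t:strong}
For almost every sequence $(\chi_j)\in\prod J_j$, the representations
$\Ind_{\Gamma_j}^\Gamma\chi_j$ converge strongly to the regular
representation of $\Gamma$. Moreover, every group commensurable with
$\Gamma$ has unitary representations with finite image which converge
strongly to its regular representation.
\end{thm}

Strongly convergent representations were first found for free groups,
by Haagerup and Thorbj{\o}rnsen \cite{HT}. Hide and Magee \cite{HM}
used strong convergence to obtain asymptotically optimal spectral gaps
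for surfaces; see \cite{LM,Za} for related results and \cite{Ma} for a
survey. The work closest to ours is that of Magee and Thomas
\cite{MT}. They treat all groups which virtually embed into
right-angled Artin groups, and deduce that closed hyperbolic
three-manifolds carry flat bundles, of growing rank, with
$\lambda\ge1-o(1)$. For representations with finite image, see
\cite{GKMP}.

Cocompact complex hyperbolic lattices admit no such embedding
\cite{Py}. To our knowledge, \tref{t:strong} gives the first lattices
in $\mathrm{SU}(n,1)$, $n\ge2$, with strongly convergent
representations. It also applies to the arithmetic real hyperbolic
lattices of quaternionic type. In particular, the reduced
$C^*$-algebras of all these groups are MF, compare \cite{Ma}. We do
not know of an earlier result like \tref{t:gap} for line bundles, even
over surfaces.

Characters of finite order correspond to cyclic covers. As usual, the
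{\em new} eigenvalues of a cover are those of the functions with mean
zero on each fiber.

\begin{thm}\label{t:cyclic}
For all large $j$ and all primes $\ell\ge(\log V_j)^3$, there is a
cyclic cover of $M_j$ of degree $\ell$ whose new eigenvalues are at
least
\begin{equation*}
  \rho^2-C\Big(\frac{\log\log(\ell V_j)}{\log V_j}\Big)^2 .
\end{equation*}
In particular, for each $\ve>0$, there are finite covers of $M$ of
arbitrarily large volume $W$ which have at most $(\log W)^{C(\ve)}$
eigenvalues below $\rho^2-\ve$.
\end{thm}

Totally geodesic hypersurfaces allow us to take $\ell=2$ and arbitrary
levels. Let $q$ be a quadratic form in $n+1$ variables over a totally
real field $k$, of signature $(n,1)$ at one real place and positive
definite at the others. In the next theorem, $\Gamma$ is a torsion
free subgroup of finite index in $\mathrm{SO}(q,\cO_k)$ which acts
cocompactly on real hyperbolic space $X$, and $\Gamma(N)\subset\Gamma$
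is the kernel of reduction modulo $N$.

\begin{thm}\label{t:double}
For all large integers $N$ and all but a fraction $1/N$ of the classes
in $H^1(\Gamma(N),\Z/2)$, the new eigenvalues of the corresponding
double cover of $\Gamma(N)\backslash X$ are at least
\begin{equation*}
  \frac{(n-1)^2}{4}-C\Big(\frac{\log\log N}{\log N}\Big)^2 .
\end{equation*}
\end{thm}

\noindent
For graphs, the spectrum of double covers was studied by Bilu and
Linial \cite{BL}, and the counterpart of \tref{t:double} is due to
Mohanty, O'Donnell and Paredes \cite{MOP}. Note that the covers in
Theorems \ref{t:cyclic} and \ref{t:double} inherit the small
eigenvalues of the congruence manifolds below them. We do not claim
that their first positive eigenvalue tends to $\rho^2$.

All four proofs use the trace method. As in \cite{PS}, averaging over
the characters leaves only the loops which are homologous to zero. To
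count these, we attach a thin subset of $X$ to each path, depending
only on its end point and its homology class. When the path is
prolonged by a geodesic segment, the segment is covered by the old and
the new subset. This yields an inequality of the type of Haagerup's
\cite{Ha}, on a large ball in the abelian cover. The subsets come from
Hecke translates of a single harmonic one-form. The only deep input is
a spectral gap for one Hecke operator.

\section*{An estimate for random characters}

In this section, $\Gamma$ is any torsion free cocompact lattice of
isometries of $X$. We fix $o\in X$ and set $|\gamma|=d(o,\gamma o)$
and $D=\diam(\Gamma\backslash X)$. Balls $B(x,r)$ are closed. For
$r\ge1$, their volume is comparable to $e^{2\rho r}$. Throughout the
paper, $c$ and $C$ denote positive constants which depend only on
$\Gamma$ and on choices made once and for all, such as $o$ and $\fp$.

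Let $\Gamma'\subset\Gamma$ be a normal subgroup of finite index $V$.
Let $\cT$ be a closed group of unitary characters of $\Gamma'$ which
is invariant under conjugation by $\Gamma$. We endow $\cT$ with its
Haar probability measure. The common kernel $\cT^\perp\subset\Gamma'$
of its elements is normal in $\Gamma$, and
$\int_\cT\chi(\gamma)\,d\chi=0$ for
$\gamma\in\Gamma'\setminus\cT^\perp$.

Let $R,L,P\ge1$. An {\em $(R,L,P)$-marking} for $\cT$ consists of a
subgroup $K\subset\Gamma$ and closed sets $Z(y)\subset X$,
$y\in\Gamma$, with the following properties.
\begin{itemize}
\item[(M1)] $K$ contains all $\gamma\in\cT^\perp$ with $|\gamma|\le L$.
\item[(M2)] $yo\in Z(y)$, and $Z(\gamma y)=\gamma Z(y)$ for all
  $\gamma\in K$.
\item[(M3)] If $d(yo,y'o)\le R$, then the geodesic segment $[yo,y'o]$
  is contained in $Z(y)\cup Z(y')$.
\item[(M4)] If $|y|\le L$, then $Z(y)\cap B(yo,R)$ can be covered by
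  at most $P$ balls of radius $1$.
\end{itemize}
We fix a unitary representation $\sigma$ of $\Gamma'$ and an integer
$m\ge1$ with $V\dim\sigma\le e^m$, and we set
$\pi_\chi=\Ind_{\Gamma'}^\Gamma(\sigma\otimes\chi)$.

\begin{lem}\label{l:norm}
Suppose that $\cT$ has an $(R,2mR,P)$-marking. Let $A_\gamma$,
$\gamma\in\Gamma$, be Hilbert--Schmidt operators on a Hilbert space,
with $A_{\gamma^{-1}}=A_\gamma^*$ and $A_\gamma=0$ for $|\gamma|>R$.
Then
\begin{equation*}
  \Big\Vert\sum_\gamma A_\gamma\otimes\pi_\chi(\gamma)\Big\Vert
  \le CP\sqrt R\,\Big(\sum_\gamma\Vert A_\gamma\Vert_{\HS}^2\Big)^{1/2}
\end{equation*}
for all $\chi\in\cT$ outside a set of measure at most $e^{-m}$.
\end{lem}

\begin{proof}
Denote the self-adjoint operator on the left by $A(\chi)$, and set
$f(\gamma)=\Vert A_\gamma\Vert_{\HS}$. Since $\Gamma'$ is normal,
$\tr\pi_\chi(\gamma)$ vanishes for $\gamma\notin\Gamma'$, and
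\begin{equation*}
  \tr\pi_\chi(\gamma)=\sum_{y\in\Gamma'\backslash\Gamma}
  \tr\sigma(y\gamma y^{-1})\,\chi(y\gamma y^{-1})
  \quad\text{for $\gamma\in\Gamma'$.}
\end{equation*}
The integral of this trace over $\cT$ has modulus at most $e^m$, and
it vanishes unless $\gamma\in\cT^\perp$. The trace of a product of at
least two Hilbert--Schmidt operators is bounded by the product of
their Hilbert--Schmidt norms. Hence, by (M1),
\begin{equation}\label{e:moment}
  \int_\cT\Vert A(\chi)\Vert^{2m}d\chi
  \le\int_\cT\tr A(\chi)^{2m}d\chi
  \le e^m\sum_{\gamma_1\cdots\gamma_{2m}\in K}
  f(\gamma_1)\cdots f(\gamma_{2m}) .
\end{equation}
Let $\Omega=\{Ky\mid |y|\le2mR\}\subset K\backslash\Gamma$. We extend
functions on $\Omega$ by zero and define an operator $F$ on
$\ell^2(\Omega)$ by
\begin{equation*}
  (F\phi)(Ky)=\sum_\gamma f(\gamma)\phi(Ky\gamma) .
\end{equation*}
The last sum in \eqref{e:moment} equals $\la F^{2m}\delta,\delta\ra$,
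where $\delta$ is the indicator function of the coset $K$. By Markov's
inequality, it therefore suffices to prove
\begin{equation}\label{e:haag}
  \Vert F\Vert\le CP\sqrt R\,\Vert f\Vert_2 .
\end{equation}

For $Ky\in\Omega$, let $S(Ky)$ be the set of $a\in\Gamma$ such that
$yao$ has distance at most $D$ from $Z(y)\cap B(yo,R)$. It is well
defined by (M2), and it has at most $CP$ elements by (M4). For cosets
outside $\Omega$, we let $S$ be empty.

Suppose that $Ky$ and $Ky\gamma$ belong to $\Omega$ and that
$|\gamma|\le R$. The closed sets $Z(y)$ and $Z(y\gamma)$ cover the
segment $[yo,y\gamma o]$, and each contains one of its end points.
Since the segment is connected, it contains a point
$z\in Z(y)\cap Z(y\gamma)$. Choose $a\in\Gamma$ with $d(yao,z)\le D$,
and set $b=\gamma^{-1}a$. Then
\begin{equation}\label{e:split}
  \gamma=ab^{-1},\quad a\in S(Ky),\quad b\in S(Ky\gamma),\quad
  d(ao,[o,\gamma o])\le D .
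\end{equation}
Set $Q(a,b)=f(ab^{-1})$ if $d(ao,[o,ab^{-1}o])\le D$, and $Q(a,b)=0$
otherwise. At most $CR$ orbit points lie within distance $D$ of a
segment of length at most $R$. Hence
\begin{equation*}
  \sum_{a,b}Q(a,b)^2\le CR\,\Vert f\Vert_2^2 .
\end{equation*}
For $\phi\in\ell^2(\Omega)$ and $x\in K\backslash\Gamma$, set
$\phi_x(a)=|\phi(xa^{-1})|$ if $a\in S(xa^{-1})$, and $\phi_x(a)=0$
otherwise. Then
\begin{equation*}
  \sum_x\Vert\phi_x\Vert_2^2
  =\sum_{Ky\in\Omega}|S(Ky)|\,|\phi(Ky)|^2\le CP\Vert\phi\Vert_2^2 .
\end{equation*}
In \eqref{e:split}, the pair $(Ky,\gamma)$ is determined by $a$, $b$
and $x=Kya=Ky\gamma b$. Therefore
\begin{equation*}
\begin{split}
  |\la F\phi,\phi'\ra|
  &\le\sum_x\sum_{a,b}Q(a,b)\,\phi'_x(a)\,\phi_x(b) \\
  &\le C\sqrt R\,\Vert f\Vert_2
    \sum_x\Vert\phi'_x\Vert_2\Vert\phi_x\Vert_2
  \le CP\sqrt R\,\Vert f\Vert_2\Vert\phi\Vert_2\Vert\phi'\Vert_2 .
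\end{split}
\end{equation*}
This proves \eqref{e:haag}.
\end{proof}

\begin{lem}\label{l:eigen}
Suppose that $\cT$ has an $(R,2mR,P)$-marking, where $R\ge2D+1$. Let
$E$ be the flat bundle over $\Gamma'\backslash X$ with holonomy
$\sigma$. Then
\begin{equation*}
  \lambda(E\otimes L_\ch)\ge\rho^2-\Big(\frac{\log(CPR)}{R}\Big)^2
\end{equation*}
for all $\chi\in\cT$ outside a set of measure at most $e^{-m}$.
\end{lem}

\begin{proof}
We identify sections of $E\otimes L_\chi$ with vector valued maps $s$
on $X$ such that $s(\gamma x)=\pi_\chi(\gamma)s(x)$ for all
$\gamma\in\Gamma$. The connection Laplacian then becomes the Laplacian
$\Delta$ of $X$. Set
\begin{equation*}
  (As)(x)=\int_{B(x,R-2D)}s .
\end{equation*}
Restricting sections to the Dirichlet domain $\cF\subset B(o,D)$ of
$\Gamma$, we get $A=\sum A_\gamma\otimes\pi_\chi(\gamma)$. Here
$A_\gamma$ is the operator on $L^2(\cF)$ whose kernel is the indicator
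function of $\{(x,x')\mid d(x,\gamma x')\le R-2D\}$. We have
$A_\gamma=0$ for $|\gamma|>R$ and $\Vert A_\gamma\Vert_{\HS}\le\vol\cF$.
By \lref{l:norm},
\begin{equation}\label{e:ball}
  \Vert A\Vert\le CP\sqrt R\,e^{\rho R}
\end{equation}
outside a set of measure at most $e^{-m}$.

Suppose that $\Delta s=(\rho^2-t^2)s$, where $0<t\le\rho$ and $s\ne0$.
By the mean value property of $X$, we have $As=h(t)s$, and the factor
$h(t)$ is the same for all solutions of this equation on $X$. One
solution is $e^{-(\rho-t)b}$, where $b$ is a Busemann function with
$b(o)=0$. Since $b\le R$ on $B(o,R)$,
\begin{equation}\label{e:selberg}
  h(t)\ge e^{-(\rho-t)R}\vol B(o,R-2D)\ge c\,e^{(\rho+t)R} .
\end{equation}
Now \eqref{e:ball} and \eqref{e:selberg} give $e^{tR}\le CP\sqrt R$.
\end{proof}

\section*{Translates of a harmonic form}

We return to the setting of \tref{t:gap}. By \eqref{e:betti}, there is
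a harmonic one-form $\alpha\ne0$ on $M$ with integral periods. We lift
it to $X$. The group $G$ is transitive on the unit tangent vectors of
$X$, and $\Gamma\backslash G$ is compact. We endow $\Gamma\backslash G$
with its invariant probability measure and set
\begin{equation*}
  \kappa(v,v')=\int_{\Gamma\backslash G}\alpha(gv)\,\alpha(gv')\,dg
\end{equation*}
for unit vectors $v\in T_xX$ and $v'\in T_{x'}X$. The next lemma is a
variant of the classical computation of invariant Hilbertian distances
on $X$, see \cite{FH}.

\begin{lem}\label{l:kernel}
We have $|\kappa(v,v')|\le Ce^{-d(x,x')}$. Furthermore, there is a
constant $\beta>0$ such that
\begin{equation*}
  \int_0^r\kappa(\dot\zeta(t),\dot\zeta(s))\,dt\ge3\beta ,
  \quad 0\le s\le r ,
\end{equation*}
for each unit speed geodesic $\zeta:[0,r]\to X$ which joins two
distinct points of $\Gamma o$.
\end{lem}

\begin{proof}
Define $u:X\to L^2(\Gamma\backslash G)$ by
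$u(x)(g)=\int_{go}^{gx}\alpha$. The map $u$ is smooth and harmonic,
and $\kappa(v,v')=\la du(v),du(v')\ra$. Since the measure is invariant
under right translations,
\begin{equation*}
  \tfrac12\Vert u(x)-u(x')\Vert^2=\psi(d(x,x'))
\end{equation*}
for some function $\psi$, and $|du|^2$ is a constant $\mu>0$. Since
$u$ is harmonic, the gradient of $\psi(d(o,\cdot))$ has divergence
$\mu$. If $a(r)$ denotes the area of a sphere of radius $r$, then
\begin{equation*}
  \psi'(r)=\frac{\mu}{a(r)}\int_0^ra(t)\,dt>0
  \quad\text{and}\quad
  \psi''=\mu-\frac{a'}{a}\psi' .
\end{equation*}
Up to a constant factor, $a(r)$ is $\sinh^{n-1}r$ or
$\sinh^{2n-1}r\cosh r$. Thus $a'/a=2\rho+O(e^{-2r})$ as $r\to\infty$.
Since $2\rho\ge1$, it follows that
\begin{equation*}
  \psi'(r)=\mu/(2\rho)+O(e^{-r})
  \quad\text{and}\quad
  \psi''(r)=O(e^{-r}) .
\end{equation*}
Now $-\kappa(v,v')$ is the mixed second derivative of $\psi(d(x,x'))$
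in the directions $v$ and $v'$. The curvature of $X$ is at most $-1$,
so the mixed second derivative of $d(x,x')$ is bounded by
$1/\sinh d(x,x')$. This gives the first assertion for $d(x,x')\ge1$.
For smaller distances, $|\kappa|\le\mu$ suffices.

The integral in the second assertion equals
\begin{equation*}
  \la u(\zeta(r))-u(\zeta(0)),du(\dot\zeta(s))\ra
  =\psi'(r-s)+\psi'(s) .
\end{equation*}
Since $r$ is at least the systole of $M$, and since $\psi'$ is
positive with a positive limit, this has a uniform positive lower
bound.
\end{proof}

We now replace the average over $\Gamma\backslash G$ by a finite one.
Let $\A$ and $\A_f$ be the adeles and the finite adeles of $k$. Write
$\Gamma=\GG(k)\cap U$, where $U$ is a compact open subgroup of
$\GG(\A_f)$. Our conditions on $\fp$ are that $\GG(k_\fp)$ is not
compact and that $U$ is a product $U_\fp\times U^\fp$ of groups at
$\fp$ and away from $\fp$. They exclude only finitely many primes.

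\begin{lem}[Clozel \cite{Cl}]\label{l:clozel}
The representation of $\GG(k_\fp)$ by right translations on the
functions of mean zero in $L^2(\GG(k)\backslash\GG(\A))$ does not have
almost invariant vectors.
\end{lem}

\noindent
More precisely, \cite{Cl} shows that the trivial representation is
isolated in the automorphic dual of $\GG(k_\fp)$, and invariant
vectors are excluded by strong approximation. If $\GG$ has rank at
least two over $k_\fp$, one may use Kazhdan's property (T) instead.

Translation of cohomology classes by the commensurator is a known
source of large Betti numbers, see \cite{Ve}. We need a quantitative
form of this idea, and use the equidistribution of Hecke points as in
\cite{COU}.

\begin{lem}\label{l:hecke}
There is a constant $c_0>0$ such that the following holds for all
large $j$, with $R=c_0j$. There is a finite family $(\alpha_i)_{i\in I}$
of translates of $\alpha$ by elements of $G$ which descend to $M_j$,
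have integral periods there, and satisfy
\begin{equation*}
  \Big|\frac1{|I|}\sum_{i\in I}\alpha_i(v)\alpha_i(v')
  -\kappa(v,v')\Big|\le e^{-R}
\end{equation*}
for all unit vectors $v,v'$ whose foot points have distance at most
$2R$.
\end{lem}

\begin{proof}
By strong approximation, $\GG(k)$ is dense in $\GG(\A_f)$. Hence
functions on $\Gamma\backslash G$ are the same as $U$-invariant
functions on $\GG(k)\backslash\GG(\A)$. Choose a compact, symmetric
generating set $\Sigma_\fp\supset U_\fp$ of $\GG(k_\fp)$ which is
invariant under $U_\fp$ on both sides, and set
$\Sigma=\Sigma_\fp\times U^\fp$. Then $\Sigma$ is a disjoint union of
cosets $a_1^{-1}U,\ldots,a_p^{-1}U$, where $a_i\in\GG(k)$ and $a_1=1$.
The average over right translations by $\Sigma$ is the operator
\begin{equation*}
  (T\Phi)(g)=\frac1p\sum_{i=1}^p\Phi(a_ig)
\end{equation*}
on $L^2(\Gamma\backslash G)$. Its norm $\theta$ on the functions of
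mean zero is less than $1$. Indeed, in adelic terms, $T\Phi$ is the
average of $p$ translates of $\Phi$, one of which is $\Phi$. If
$\Vert\Phi\Vert_2=1$ and $\Vert T\Phi\Vert_2$ is close to $1$, then
all these translates are close to $\Phi$. Then $\Phi$ is almost
invariant under $\Sigma_\fp$, which is excluded by \lref{l:clozel}.

Endow $G$ with a left invariant Riemannian metric, and let
$\nu=\dim G$. Suppose that $\Phi$ and its Lipschitz constant are
bounded by $H>0$. Then $\Psi=T^h\Phi-\int\Phi$ is $H$-Lipschitz, and
$\Vert\Psi\Vert_2\le\theta^hH$. Set $\eta=\sup|\Psi|/H\le2$. We have
$|\Psi|\ge\eta H/2$ on a ball of radius $\eta/2$ in the compact
manifold $\Gamma\backslash G$. Hence $c\,\eta^{\nu+2}\le\theta^{2h}$,
that is,
\begin{equation}\label{e:equi}
  \sup\Big|T^h\Phi-\int\Phi\Big|\le CH\theta^{2h/(\nu+2)} .
\end{equation}

Let $I=\{1,\ldots,p\}^h$. For $i=(i_1,\ldots,i_h)$, set
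$a=a_{i_1}\cdots a_{i_h}$ and $\alpha_i=a^*\alpha$. The component of
$a$ away from $\fp$ lies in $U^\fp$, and the entries of $a^{\pm1}$
have $\fp$-adic valuation at least $-Ch$. If $h=\lfloor c_1j\rfloor$,
with $c_1>0$ small and $j$ large, then
$a\Gamma_ja^{-1}\subset\GG(k)\cap U=\Gamma$. Therefore $\alpha_i$
descends to $M_j$ and has integral periods.

Fix a unit vector $v_0\in T_oX$, and write $v=g_0v_0$ and
$v'=g_0g_1v_0$ with $g_0,g_1\in G$. The function
$\Phi(g)=\alpha(gv_0)\,\alpha(gg_1v_0)$ on $\Gamma\backslash G$
satisfies
\begin{equation*}
  (T^h\Phi)(g_0)=\frac1{|I|}\sum_{i\in I}\alpha_i(v)\alpha_i(v')
  \quad\text{and}\quad
  \int\Phi=\kappa(v,v') .
\end{equation*}
Right translation by $g_1$ has Lipschitz constant
$\Vert\Ad g_1^{-1}\Vert$. Since $d(o,g_1o)\le2R$, we can take
$H=Ce^{CR}$ in \eqref{e:equi}. For $c_0$ small and $j$ large, the
right hand side of \eqref{e:equi} is then at most $e^{-R}$.
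\end{proof}

We denote by $J_j[\ell]$ the subgroup of those $\chi\in J_j$ with
$\chi^\ell=1$. The groups $J_j$ and $J_j[\ell]$ are invariant under
conjugation by $\Gamma$.

\begin{lem}\label{l:marking}
Let $j$ be large, $R=c_0j$, and $R\le L\le e^{R/3}$. Then $J_j$ has an
$(R,L,CL^{2+4\rho})$-marking. The same holds for $J_j[\ell]$ if
$\ell>L\Vert\alpha\Vert_\infty$.
\end{lem}

\begin{proof}
Endow $\R^I$ with the inner product
$\la\xi,\xi'\ra=|I|^{-1}\sum\xi_i\xi'_i$, and define $w:X\to\R^I$ by
$w_i(x)=\int_o^x\alpha_i$. By \lref{l:hecke},
\begin{equation}\label{e:approx}
  |\la dw(v),dw(v')\ra-\kappa(v,v')|\le e^{-R}
\end{equation}
for unit vectors whose foot points have distance at most $2R$. For
$\gamma\in\Gamma_j$, we have $w(\gamma x)=w(x)+w(\gamma o)$, and the
coordinates of $w(\gamma o)$ are the values on $\gamma$ of classes in
$H^1(M_j,\Z)$. Let
\begin{equation*}
  K=\{\gamma\in\Gamma_j\mid w(\gamma o)=0\} .
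\end{equation*}
Then $K$ is a subgroup which contains $J_j^\perp$. If
$\gamma\in J_j[\ell]^\perp$ and $|\gamma|\le L$, then the integers
$w_i(\gamma o)$ are divisible by $\ell$ and bounded by
$L\Vert\alpha\Vert_\infty<\ell$, and hence $\gamma\in K$. This proves
(M1).

For $y\in\Gamma$, let $Z(y)$ consist of $yo$ and of all $z\in X$ such
that
\begin{equation}\label{e:lit}
  \la w(yo),dw(v)\ra\ge\beta
  \quad\text{for some unit vector $v\in T_zX$.}
\end{equation}
This set is closed. Since $w$ is invariant under $K$, (M2) holds.

Let $\zeta:[0,r]\to X$ be the unit speed geodesic from $yo$ to $y'o$,
where $0<r\le R$. By \lref{l:kernel} and \eqref{e:approx},
\begin{equation*}
\begin{split}
  \la w(y'o)-w(yo),dw(\dot\zeta(s))\ra
  &=\int_0^r\la dw(\dot\zeta(t)),dw(\dot\zeta(s))\ra\,dt \\
  &\ge3\beta-Re^{-R}\ge2\beta
\end{split}
\end{equation*}
for all $s\in[0,r]$, since $j$ is large. Hence $\zeta(s)$ belongs to
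$Z(y')$, with $v=\dot\zeta(s)$, or to $Z(y)$, with $v=-\dot\zeta(s)$.
This proves (M3).

Finally, let $|y|\le L$, so that $|w(yo)|\le L\Vert\alpha\Vert_\infty$.
Let $0<\tau\le R$. Suppose that $z_1,\ldots,z_N\in B(yo,R)$ have
pairwise distances at least $\tau$ and satisfy \eqref{e:lit}, with
unit vectors $v_1,\ldots,v_N$. By the Cauchy--Schwarz inequality,
\lref{l:kernel} and \eqref{e:approx},
\begin{equation*}
  N^2\le\frac{|w(yo)|^2}{\beta^2}\,\Big|\sum_{l=1}^Ndw(v_l)\Big|^2
  \le C_1L^2\big(N+N^2e^{-\tau}\big)
\end{equation*}
with a constant $C_1\ge1$. We choose $\tau$ such that
$e^\tau=2C_1L^2$. Then $\tau\le R$ for large $j$, since
$L\le e^{R/3}$, and we obtain $N\le2C_1L^2$. By taking a maximal
family of such points, we see that $Z(y)\cap B(yo,R)$ is covered by at
most $2C_1L^2+1$ balls of radius $\tau$. Each of them is covered by
$Ce^{2\rho\tau}\le CL^{4\rho}$ balls of radius $1$. This proves (M4).
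\end{proof}

\section*{Proof of \tref{t:gap}}

Let $\gamma\in\Gamma_j$, $\gamma\ne1$. Some entry of the matrix
$\gamma-1$ is a nonzero element of $\fp^j$, and so it has absolute
value at least $e^{cj}$ at some archimedean place. On the other hand,
the entries are bounded by $Ce^{C|\gamma|}$, by the Cartan
decomposition of $G$. Hence, for large $j$, a ball of radius $cj$
embeds into $M_j$. Since $\Gamma/\Gamma_j$ is a subgroup of
$\mathrm{SL}_d(\cO_k/\fp^j)$, we conclude that
\begin{equation}\label{e:index}
  cj\le\log V_j\le Cj .
\end{equation}

Let $R=c_0j$ and $L=2mR$. By \eqref{e:index}, $R$ is comparable to
$\log V_j$, and $R\le Cm$. If $L>e^{R/3}$, then $\log m\ge R/4$ for
large $j$. In this case the asserted lower bound is negative for $C$
large enough, and there is nothing to prove.

If $L\le e^{R/3}$, then $J_j$ has an $(R,L,P)$-marking with
$P=CL^{2+4\rho}$, by \lref{l:marking}. Since $\log(CPR)\le C\log m$,
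the first assertion follows from \lref{l:eigen}. For the second, we
take the trivial line bundle for $E$ and $m=\lceil\log V_j\rceil$, and
we use \eqref{e:upper} with $r=cj$. \qed

\section*{Proof of \tref{t:strong}}

Choose $\chi_j$ at random, either in $J_j$ for all $j$ or in
$J_j[j^3]$ for all $j$, and set $\pi_j=\Ind_{\Gamma_j}^\Gamma\chi_j$.
Let $R=c_0j$ and $m=\lceil\log V_j\rceil$. Then $L=2mR\le Cj^2$. For
large $j$, \lref{l:marking} gives an $(R,L,P)$-marking with
$P\le Cj^C$ in both cases.

Let $z\in\C[\Gamma]$ be supported in $\{|\gamma|\le r\}$, where $r>0$.
We use the power trick which commonly accompanies Haagerup's
inequality, compare \cite{LM}. Set $N=\lfloor R/2r\rfloor$. The
element $(z^*z)^N$ is self-adjoint and supported in
$\{|\gamma|\le R\}$. The $\ell^2$-norm of its coefficients is at most
$\Vert\reg(z)\Vert^{2N}$. By \lref{l:norm}, with scalar coefficients,
\begin{equation*}
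  \Vert\pi_j(z)\Vert^{2N}=\Vert\pi_j((z^*z)^N)\Vert
  \le Cj^C\Vert\reg(z)\Vert^{2N}
\end{equation*}
outside a set of measure at most $1/V_j$. Now $N$ grows linearly in
$j$, and $\sum1/V_j<\infty$ by \eqref{e:index}. By the Borel--Cantelli
lemma, we have
\begin{equation*}
  \limsup_{j\to\infty}\Vert\pi_j(z)\Vert\le\Vert\reg(z)\Vert
\end{equation*}
almost surely. This holds simultaneously for all $z$ with rational
real and imaginary parts, and then for all $z$ by continuity.

For the reverse inequality, note that $\tr\pi_j(\gamma)=0$ for
$\gamma\notin\Gamma_j$ and that $\bigcap\Gamma_j=\{1\}$. For fixed $N$
and large $j$, the normalized trace of $\pi_j((z^*z)^N)$ is therefore
the coefficient $t_N$ of the identity in $(z^*z)^N$. Hence
$\liminf\Vert\pi_j(z)\Vert\ge t_N^{1/2N}$. The canonical trace of the
reduced $C^*$-algebra is faithful, so $t_N^{1/2N}$ tends to
$\Vert\reg(z)\Vert$.

This proves strong convergence in both cases. If $\chi_j\in J_j[j^3]$,
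then $\pi_j$ has finite image. Strong convergence is preserved under
restriction to subgroups and under induction from subgroups of finite
index, see \cite[Lemma 7.1]{LM} and \cite[\S2]{Ma}. Both operations
preserve finiteness of the image, and the last assertion follows. \qed

\section*{Proof of \tref{t:cyclic}}

Let $R=c_0j$, $m=\lceil\log(\ell V_j)\rceil$ and $L=2mR$. As in the
proof of \tref{t:gap}, we may assume that $L\le e^{R/3}$. Since
$\ell\ge(\log V_j)^3$, we have $L\le C\ell^{2/3}$. For large $j$,
\lref{l:marking} therefore applies to $J_j[\ell]$.

If $\chi$ is uniformly distributed in $J_j[\ell]$, then so is $\chi^i$
for $0<i<\ell$. By \lref{l:eigen}, the probability that
\begin{equation*}
  \lambda(L_{\chi^i})<\rho^2-C\Big(\frac{\log m}{\log V_j}\Big)^2
\end{equation*}
for one of these $i$ is at most $\ell e^{-m}\le1/V_j$. The probability
that $\chi=1$ is at most $1/\ell$. Choose a character $\chi$ for which
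neither event occurs. Its kernel defines a cyclic cover of $M_j$ of
degree $\ell$, whose new spectrum is the union of the spectra of the
bundles $L_{\chi^i}$, $0<i<\ell$. This proves the first assertion.

Given $\ve>0$, choose $\eta>0$ with $4C\eta^2\le\ve$, and choose a
prime $\ell$ between $\exp(V_j^\eta)$ and $2\exp(V_j^\eta)$. For large
$j$, the cover has no new eigenvalue below $\rho^2-\ve$, and its
volume $W$ satisfies $V_j\le(\log W)^{1/\eta}$. It remains to note
that $M_j$ has at most $CV_j$ eigenvalues below $\rho^2$. Indeed,
consider the operator $A$ from the proof of \lref{l:eigen} on
$L^2(M_j)$, with $2D+1$ in place of $R$. Then
$\Vert A\Vert_{\HS}^2\le CV_j$. By \eqref{e:selberg}, each eigenvalue
below $\rho^2$ contributes at least $c^2$ to $\Vert A\Vert_{\HS}^2$.
\qed

\section*{Proof of \tref{t:double}}

We construct a marking for $\cT=\Hom(\Gamma(N),\{\pm1\})$, with
hyperplanes in place of harmonic forms.

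Hyperplanes of the form $v^\perp\cap X$, with $v\in\cO_k^{n+1}$, are
dense among all hyperplanes of $X$. A geodesic segment of length $1$
is crossed perpendicularly, at interior points, by three hyperplanes
with pairwise distances at least $1/4$. We approximate these by
hyperplanes of the above form and use that $\Gamma$ is cocompact. In
this way we obtain finitely many $\Gamma$-orbits of vectors $v$ such
that the set $\cW$ of their hyperplanes, called {\em walls}, has the
following property. Each segment of length $1$ is crossed
transversally, at interior points, by three walls with pairwise
distances at least $1/5$.

The form $q$ takes finitely many values on these vectors, and it is
definite at all real places but one. If the wall $v^\perp$ meets
$B(o,r)$, it follows that all conjugates of the coordinates of $v$ are
bounded by $Ce^r$. In particular, $\cW$ is locally finite. We may
assume that $o$ lies on no wall.

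Let $R=\log N-C_2$, where $C_2$ is a large constant. Suppose that
$\gamma\in\Gamma(N)$ and that the walls of $v$ and $\gamma v$ both
meet $B(o,R+1)$. Then the coordinates of $(\gamma v-v)/N$ are
algebraic integers whose conjugates all have modulus less than $1$.
Hence $\gamma v=v$. Since $\Gamma(N)$ is normal, we conclude:
\begin{itemize}
\item[($*$)] For each $y\in\Gamma$, at most one wall in each
  $\Gamma(N)$-orbit meets $B(yo,R+1)$.
\end{itemize}

For $y\in\Gamma$, let $\omega(y)$ be the set of $\Gamma(N)$-orbits
which contain an odd number of walls separating $o$ from $yo$. It has
at most $C(|y|+1)$ elements. We add such sets modulo $2$. Then
$\omega(y)+\omega(y')$ consists of the orbits which contain an odd
number of walls separating $yo$ from $y'o$. In particular,
\begin{equation*}
  \omega(\gamma y)=\omega(\gamma)+\omega(y)
  \quad\text{for $\gamma\in\Gamma(N)$.}
\end{equation*}
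Thus $\omega$ is a homomorphism on $\Gamma(N)$, and its kernel $K$
contains $\cT^\perp$. Let $Z(y)$ consist of $B(yo,1)$ and of all
points within distance $1$ of two walls whose distance is at least
$1/5$ and whose orbits belong to $\omega(y)$. This set is closed, and
(M1) and (M2) hold.

Let $z\in[yo,y'o]$, where $d(yo,y'o)\le R$. If $d(yo,y'o)\le1$, then
$z\in Z(y)$. Otherwise $z$ lies on a subsegment of length $1$, which
is crossed by three walls as above. By ($*$), the orbit of each of
these walls belongs to $\omega(y)+\omega(y')$. Hence two of the walls
have their orbits in $\omega(y)$, or two have them in $\omega(y')$.
This proves (M3).

If $|y|\le L$, then ($*$) shows that at most $CL$ walls with orbit in
$\omega(y)$ meet $B(yo,R+1)$. The points within distance $1$ of two
hyperplanes at distance at least $1/5$ form a set of uniformly bounded
diameter, because the hyperplanes diverge from their common
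perpendicular. This proves (M4) with $P=CL^2$.

We have $[\Gamma:\Gamma(N)]\le N^C$ for some $C\ge1$. We apply
\lref{l:eigen} with $\sigma$ trivial, $m=\lceil C\log N\rceil$ and
$L=2mR$. The new spectrum of the double cover defined by $\chi\in\cT$
is the spectrum of $L_\chi$, and the theorem follows. \qed

\end{document}
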